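\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\allowdisplaybreaks

\begin{document}
\title[The energy threshold for real sequences]{The additive energy threshold for the pair correlation of dilated real sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11K06, 11J83; Secondary 11B30, 11J71}
\keywords{Pair correlation, additive energy, incidences, Diophantine inequality.}

\begin{abstract}
Aistleitner, El-Baz and Munsch proved that almost all dilates of a well-spaced real sequence have Poissonian pair correlation if its additive energy is $O(N^{183/76-\delta})$. Kerr and Wang replaced $183/76$ by $5/2$, and proved a general criterion in which the admissible exponent $3-\kappa-\delta$ depends on a growth parameter $\kappa<1$. We show that for every such $\kappa$ it suffices that the energy at scale $1/N$ is $O(N^3/(\log N)^{1+\ve})$. More precisely, the threshold in this class of real sequences is $N^3(\log N)^{-1}\exp(-(\log\log N)^{1/2+o(1)})$. The class contains every sequence with $x_{n+1}-x_n\geq n^\delta$. The main tool is an inverse theorem for sets in which many ratios of differences are close to Farey fractions.
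\end{abstract}

\maketitle

\section{Introduction and statement of results}

Uniform distribution modulo one requires that the fractional parts of a sequence visit each fixed interval with the correct frequency. The pair correlation is a much finer test, which examines the first $N$ terms at the scale $1/N$. For an increasing real sequence $(x_n)_{n\geq1}$ and $\alpha\in\R$, put
\[
R_N(s,\alpha)=\frac1N\,\#\Big\{1\leq m\neq n\leq N:\ \|\alpha(x_m-x_n)\|\leq \frac sN\Big\},
\]
where $\|\cdot\|$ is the distance to the nearest integer. One says that $(x_n\alpha)_n$ has Poissonian pair correlation if $R_N(s,\alpha)\to2s$ for all $s>0$, as happens for independent uniform random points.

The study of this property for almost all $\alpha$ began with Rudnick, Sarnak and Zaharescu \cite{rs,rz}. For integer sequences it is tied to the additive energy $E_N$, the number of solutions of $x_{n_1}-x_{n_2}+x_{n_3}-x_{n_4}=0$ with all $n_i\leq N$. Aistleitner, Larcher and Lewko \cite{all} showed that $E_N\ll N^{3-\delta}$ is sufficient. Bloom and Walker \cite{bw} weakened this to $E_N\ll N^3/(\log N)^C$ with a large constant $C$, which was made explicit in \cite{bm}. The primes show that $C=1$ is not admissible \cite{walker}; see also \cite{bcgw}.

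For real sequences the equation becomes an inequality. Let $E^*_{N,\gamma}$ be the number of solutions of
\[
|x_{n_1}-x_{n_2}+x_{n_3}-x_{n_4}|<\gamma,\qquad n_1,\dots,n_4\leq N,
\]
and let $E_N^*=E^*_{N,1}$. Following work of Rudnick and Technau \cite{rt}, Aistleitner, El-Baz and Munsch \cite[Theorem 1]{aem} obtained Poissonian pair correlation for almost all $\alpha$ when $x_{n+1}-x_n\gg1$ and $E_N^*\ll N^{183/76-\delta}$. Kerr and Wang \cite{kw} reached $E_N^*\ll N^{5/2-\delta}$. They deduced this from a criterion whose hypotheses are that, for some $\eta>2/3$ and $0\leq\kappa<1$,
\begin{equation}\label{kwcond}
x_{n+1}-x_n\gg n^{\eta-1},\qquad \sum_{\substack{m<n\leq N\\ x_n-x_m\geq1}}(x_n-x_m)^{-1/2}\ll N^{1+\kappa/2},\qquad E^*_{N,1/N}\ll N^{3-\kappa-\delta}.
\end{equation}
So the exponent $3-\delta$ is reached only for sequences of at least quadratic growth. We show that the energy condition need not depend on $\kappa$, and that a saving of slightly more than one logarithm is enough. We write $\log_j$ for the $j$-fold iterated logarithm.

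\begin{thm}\label{th1}
There is an absolute constant $C$ with the following property. Let $(x_n)_{n\geq1}$ be a real sequence such that, for some $\delta>0$,
\begin{equation}\label{growth}
x_{n+1}-x_n\gg n^{-1+\delta}\qquad\text{and}\qquad \Sigma_N:=\sum_{m<n\leq N}(x_n-x_m)^{-1/2}\ll N^{3/2-\delta}.
\end{equation}
Suppose that
\begin{equation}\label{energy}
E^*_{N,1/N}\ll\frac{N^3}{\log N\,\exp\big(C\sqrt{\log_2N\log_3N}\big)}.
\end{equation}
Then $(x_n\alpha)_{n\geq1}$ has Poissonian pair correlation for almost all $\alpha\in\R$.
\end{thm}

In particular $E^*_{N,1/N}\ll N^3/(\log N)^{1+\ve}$ suffices for any $\ve>0$. Condition \eqref{growth} holds whenever $x_{n+1}-x_n\gg n^{\ve}$ for some $\ve>0$. It also follows from the first two conditions in \eqref{kwcond}, for any $\kappa<1$, because differences smaller than $1$ then contribute $O(N^{4/3})$ to $\Sigma_N$. Thus Theorem \ref{th1} contains the criterion of Kerr and Wang. It also contains \cite[Theorem 1]{aem}, in the form which was obtained there under the Lindel\"of hypothesis.

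\begin{thm}\label{th2}
Suppose that $x_{n+1}-x_n\gg1$ and $E_N^*\ll N^{3-\delta}$ for some $\delta>0$. Then $(x_n\alpha)_{n\geq1}$ has Poissonian pair correlation for almost all $\alpha\in\R$.
\end{thm}

The next statement shows that Theorem \ref{th1} is sharp, apart from the power of $\log_3N$ in \eqref{energy}.

\begin{thm}\label{th3}
There are $c>0$ and an integer sequence with $x_{n+1}-x_n\geq n$ and
\[
E^*_{N,1/N}\ll\frac{N^3}{\log N\,\exp\big(c\sqrt{\log_2N/\log_3N}\big)},
\]
such that for almost all $\alpha$ the sequence $(x_n\alpha)_{n\geq1}$ does not have Poissonian pair correlation.
\end{thm}

The variance of $R_N$ is governed by pairs of differences whose ratio is very close to a fraction with denominator at most about $N$. For integer sequences these relations are exact, and one can multiply many of them together. For real sequences they are approximate, and the product of two may already carry no information. This is why $\kappa$ appears in \eqref{kwcond}. We regard the fractions as slopes determined by the planar set $\{(x_m,x_n)\}$, and use configurations with neighbouring slopes to produce new slopes whose denominators factor into small integers. These can be multiplied one small factor at a time. No bound for the zeta function is needed. We do not remove the growth condition \eqref{growth}; see Section \ref{sec_close}.

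\section{Preliminaries}

Multiplying $(x_n)_n$ by a positive integer preserves \eqref{growth} and \eqref{energy}. So it suffices to consider $\alpha\in[-1,1]$, with the uniform probability measure $\mu$. Fix $s>0$. After decreasing $\delta$ we may assume that $\delta<1/10$, that $N$ is large, and that $A=\{x_1,\dots,x_N\}$ satisfies
\begin{equation}\label{standing}
|x-y|\geq N^{-1+\delta}\quad(x\neq y\in A),\qquad \Sigma:=\Sigma_N\leq N^{3/2-\delta}.
\end{equation}
Until Section \ref{sec_end} we use nothing else about $A$. Implied constants may depend on $s$ and $\delta$, and $|\cdot|$ denotes cardinality or Lebesgue measure. We set
\[
\ell=\log_2N,\qquad M=(\log N)^2,\qquad \gamma_1=(\log N)^3/N,\qquad L=\exp(\ell^{50}).
\]

For $B,B'\subset A$, let $E(B)\leq N^3$ be the energy of $B$ at scale $1/N$, and let $\cD(B,B')$ be the multi-set of positive differences $x-y$ with $x\in B$, $y\in B'$. A difference is \emph{long} if it is at least $N^{1+\delta}$. By \eqref{standing}, all but at most $N^{2-\delta/2}$ elements of $\cD(A,A)$ are long. For $\cD\subset\cD(A,A)$ and $1/N\leq\gamma\leq N^{-1+\delta/4}$ define
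\[
\vp_{\cD,\gamma}(t)=\frac1{N^2\gamma}\,\#\{z\in\cD:|z-t|\leq\gamma\}.
\]
This function is supported in $(0,\infty)$ and has integral at most $1$. Moreover
\begin{equation}\label{L2}
\|\vp_{\cD(B,B'),\gamma}\|_2^2\ll N^{-3}\sqrt{E(B)E(B')}.
\end{equation}
To see this, cover $[-\gamma,\gamma]$ by $O(N\gamma)$ half-open intervals of length $1/N$. This bounds the left side by $O(N^{-3})$ times the number of solutions of $|(x-x')-(y-y')|<1/N$ with $x,x'\in B$ and $y,y'\in B'$. Now sort the differences into intervals of length $1/N$ and apply Cauchy--Schwarz.

On $L^2(0,\infty)$ we use the operators
\[
T_af(t)=f(at),\qquad S_H=\sum_{H\leq a<2H}T_a,\qquad S_{\leq H}=\sum_{a\leq H}T_a,
\]
where $a$ is a positive integer. Let $\cN(a,b;\rho)$ count the $(z,z')\in\cD\times\cD'$ with $|bz-az'|\leq\rho$, and put $h=\max(a,b)$. Intersecting the intervals $|at-z|\leq\gamma$ and $|bt-z'|\leq\gamma$ gives
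\begin{equation}\label{inner}
\frac{\cN(a,b;\gamma h)}{N^4\gamma h}\leq\langle T_a\vp_{\cD,\gamma},T_b\vp_{\cD',\gamma}\rangle\leq\frac{2\cN(a,b;2\gamma h)}{N^4\gamma h}.
\end{equation}
Under the Mellin transform, $T_a$ becomes multiplication by $a^{-1/2-it}$. Hence H\"older's inequality shows, for any linear combination $S$ of the $T_a$, that
\begin{equation}\label{holder}
\|S^jf\|_2\leq\|f\|_2^{1-j/k}\,\|S^kf\|_2^{j/k}\qquad(1\leq j\leq k).
\end{equation}

We need two consequences of results in additive combinatorics. The Balog--Szemer\'edi--Gowers theorem and the inequalities of Pl\"unnecke and Ruzsa can be found in \cite{tv}.

\begin{lemma}\label{bsg}
Let $K\geq2$ and $G\subset X\times Y\subset\Z^2$. Suppose that $|G|\geq U^2/K$, and that each of $X$, $Y$ and $\{x+y:(x,y)\in G\}$ has at most $KU$ elements. Then some $G'\subset G$ with $|G'|\geq U^2/K^{O(1)}$ satisfies $|\{mx+y:(x,y)\in G'\}|\leq K^{O(\log 2m)}U$ for all integers $m\geq1$.
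\end{lemma}

\begin{proof}
Under these hypotheses the Balog--Szemer\'edi--Gowers theorem gives subsets of $X$ and $Y$ of size at least $U/K^{O(1)}$ whose sumset has size at most $K^{O(1)}U$. Apply it after deleting the $x$ of less than half the average degree, and call the first subset $X'$. Then $|X'-X'|\leq K^{O(1)}|X'|$. Apply it again to $G\cap(X'\times Y)$, after deleting the $y$ of less than half the average degree, to get $X''\subset X'$ and $Y'$. The set $G'=G\cap(X'\times Y')$ is large enough. By Ruzsa's triangle inequality,
\[
|m\cdot X'+Y'|\leq|m\cdot X'-X'|\,|X''+Y'|/|X''|,
\]
where $m\cdot X'$ is the dilate. Finally, Bukh \cite{bukh} proved that $|X'-X'|\leq K'|X'|$ implies $|m\cdot X'-X'|\leq K'^{\,O(\log2m)}|X'|$.
\end{proof}

By a \emph{progression of rank $d$} we mean a set
\[
\cB=\{n_1g_1+\dots+n_{d-1}g_{d-1}+t:\ n_i\in\Z,\ |n_i|\leq N_i,\ |t|\leq\rho\}\subset\R,
\]
with $N_i\in\mathbb N$ and $\rho\geq1/N$. The $k$-fold sumset $k\cB$ is a progression of the same rank, and $|k\cB|\leq k^d|\cB|$.

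\begin{lemma}\label{freiman}
If $B\subset A$ and $E(B)\geq N^3\exp(-\ell^7)$, then there is a progression $\cB$ of rank $d$, with $2^d\leq L$ and $|\cB|\leq L$, which contains $[x-\gamma_1,x+\gamma_1]$ for at least $N/L$ elements $x\in B$.
\end{lemma}

\begin{proof}
The integers $\lfloor Nx\rfloor$, $x\in B$, are distinct and have additive energy $\gg E(B)$. By the Balog--Szemer\'edi--Gowers theorem they contain a set $X$ with $|X|\geq N/K$ and $|X+X|\leq K|X|$, where $\log K\ll\ell^7$. By Sanders \cite[Theorem 1.1]{sanders}, $2X-2X$ contains a symmetric generalized arithmetic progression $\mathcal P$ of rank $O(\log^62K)$ and size at least $\exp(-O(\log^72K))|X|$. Since $|X+\mathcal P|\leq K^5|X|$, some translate $t+\mathcal P$ contains at least $|\mathcal P|/K^5$ elements of $X$. Take $\cB=N^{-1}(\mathcal P+\{0,\pm t\})+[-2\gamma_1,2\gamma_1]$.
\end{proof}

Expectations are computed in Section \ref{sec_av}. The variance bound is stated in Section \ref{sec_var} and proved in Sections \ref{sec_inc}--\ref{sec_prog}. The three theorems are deduced in Sections \ref{sec_end}--\ref{sec_ex}.

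\section{Proof of Theorem \ref{th1}: Controlling expectations}\label{sec_av}

Put $\cA_z=\{\alpha\in[-1,1]:\|\alpha z\|\leq s/N\}$. For $0<\tau\leq1$, periodicity gives $\mu(\cA_z\cap[-\tau,\tau])=\frac{2s}N(\tau+O(1/z))$. Let
\[
R=\frac2N\sum_{z\in\cD(A,A)\text{ long}}\mathbf 1_{\cA_z}\leq R_N(s,\cdot).
\]
The sum of $1/z$ over all differences is at most $N^{1/2}\Sigma\leq N^{2-\delta}$. Therefore
\begin{equation}\label{expect}
\int(R_N-R)\,d\mu\ll N^{-\delta/2},\qquad \int_{-\tau}^{\tau}R\,d\mu=2s\tau+O(N^{-\delta/2}).
\end{equation}

\section{Proof of Theorem \ref{th1}: Controlling variances}\label{sec_var}

Even for a random set of integers, a few values of $\alpha$ enlarge the variance by a factor $\log N$. We cannot afford this, so we remove a small set first.

\begin{lemma}\label{main}
There are an absolute constant $C_0$ and a set $\cX\subset[-1,1]$ with $\mu(\cX)\ll1/M$ such that
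\[
\int_{[-1,1]\setminus\cX}(R-2s)^2\,d\mu\ll\exp\big(C_0\sqrt{\ell\log\ell}\big)\Big(\frac{E(A)}{N^3}+\frac1M\Big).
\]
\end{lemma}

We start from a real version of the overlap estimate in \cite[Section 3]{bcgw}. Numbers $\gamma=2^i/N$ with $i\geq0$ will be called \emph{dyadic scales}.

\begin{lemma}\label{overlap}
Let $z\geq z'$ be long differences. There is a set $\cC=\cC_{z,z'}$ with
\[
\mu\big((\cA_z\cap\cA_{z'})\setminus\cC\big)\leq\frac{4s^2}{N^2}+O\Big(\frac1{MN^2}\Big)
\]
and the following property. Either $\cC\subset[-1/M,1/M]$, or there are coprime integers $1\leq b\leq a\leq MN$ and a dyadic scale $\gamma\leq\gamma_1$ such that
\begin{equation}\label{resonant}
|bz-az'|\leq\gamma a,\qquad\mu(\cC)\ll\frac1{N^2\gamma a},\qquad \Big\|\frac{\alpha z}a\Big\|\leq\frac s{Na}\quad(\alpha\in\cC).
\end{equation}
\end{lemma}

\begin{proof}
By Dirichlet's theorem there are coprime $0\leq b\leq a\leq MN$ such that $\theta=bz-az'$ satisfies $|\theta|\leq z/(MN)$. For real $k,k'$ let $\Psi(k,k')$ be the $\mu$-measure of the set
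\[
\{\alpha\in[-1,1]:\ |\alpha z-k|\leq s/N,\ |\alpha z'-k'|\leq s/N\}.
\]
Let $\cC$ be the union of these sets over the integers $k,k'$ with $bk=ak'$.

The function $\Psi$ has integral $4s^2/N^2$ and is at most $s/(Nz)$. It vanishes unless $h=bk-ak'$ satisfies $|h|\leq|\theta|+2sa/N$. Choose integers with $ba^*-ab^*=1$, and put $G(h)=\int\Psi(ta+ha^*,tb+hb^*)\,dt$. Both $\Psi$ and $G$ are marginals of a symmetric convex body, so they are even and log-concave. Hence the sum of $\Psi$ over the integer points with given $h$ is at most $G(h)+s/(Nz)$, and $\sum_{h\neq0}G(h)\leq\int G=4s^2/N^2$. The total error is $\ll(|\theta|+a/N)/(Nz)\ll1/(MN^2)$.

On $\cC$ we have $a\mid k$ and $|\alpha\theta|\leq2sa/N$. If $|\theta|>2sMa/N$, then $\cC\subset[-1/M,1/M]$. Otherwise $b\geq1$, and we take the least dyadic scale with $|\theta|\leq\gamma a$. Then $|\alpha|\ll1/(N\gamma)$ on $\cC$. Since $a/z\leq1/(N\gamma)$, we obtain \eqref{resonant}.
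\end{proof}

In the second case we call $(z,z')$ \emph{resonant of height $a$}. For any $\cX\supset[-1/M,1/M]$ the lemma gives
\begin{equation}\label{second}
\int_{[-1,1]\setminus\cX}R^2\,d\mu\leq4s^2+O\Big(\frac1M\Big)+\frac8{N^2}\sum_{(z,z')\text{ resonant}}\mu(\cC_{z,z'}\setminus\cX).
\end{equation}
By \eqref{inner}, the resonant pairs in $\cD\times\cD'$ of height at most $H$ contribute to the last term
\begin{equation}\label{contribution}
\ll\sum_{\gamma\leq\gamma_1\text{ dyadic}}\|S_{\leq H}\vp_{\cD,\gamma}\|_2\,\|S_{\leq H}\vp_{\cD',\gamma}\|_2.
\end{equation}
This sum has $O(\ell)$ terms.

\section{Proof of Lemma \ref{main}: Counting solutions via incidences}\label{sec_inc}

Fix $0<\gamma\leq N^{-1+\delta/2}$ and $Y\geq1$. An \emph{incidence} is a triple $(v,w,\lambda)$, where $v\neq w$ lie in $A^2$, the number $\lambda\in[1/3,3]$ is a fraction with denominator at most $Y$, and $v-w=(z,z')$ satisfies $|z'-\lambda z|\leq\gamma$. By \eqref{standing}, $z$ and $z'$ are then non-zero, of the same sign and of comparable size. The incidence is \emph{$r$-rich} if at least $r$ incidences have the same $v$ and $\lambda$. The next lemma adapts the usual proof of the Szemer\'edi--Trotter theorem for Cartesian products; compare \cite{st}.

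\begin{lemma}\label{rich}
For $r\geq1$, the number of $r$-rich incidences is $\ll N^4/r+r\gamma Y^2\Sigma^2$. The number of incidences with $|z|\leq100\gamma Y^2$ is $\ll\gamma Y^2\Sigma^2$.
\end{lemma}

\begin{proof}
The fractions are $Y^{-2}$-separated, so a pair $(v,w)$ occurs in $\ll1+\gamma Y^2|zz'|^{-1/2}$ incidences. This proves the second claim. It also shows that
\begin{equation}\label{pairs}
\text{any $n$ pairs $(v,w)$ occur in $\ll n+\gamma Y^2\Sigma^2$ incidences,}
\end{equation}
which proves the first claim for $r\leq20$.

For each $\lambda$ consider the strips $\{(x,x')\in A^2:(j-1)\gamma\leq x'-\lambda x<(j+2)\gamma\}$, $j\in\Z$. Each point is in three strips, and each $r$-rich incidence lies in a strip with at least $r$ points. The points of a strip form a chain which increases in both coordinates, so we may assume $20<r\leq N$. Split $A$ into $\lfloor r/4\rfloor$ blocks of $O(N/r)$ consecutive elements. This splits $A^2$ into cells, of which a strip meets at most $r/2$. Suppose a strip has $m\geq r$ points, and $p$ ordered pairs of distinct points in a common cell. Then $m^2\leq\frac r2(m+p)$ by Cauchy--Schwarz, so $m^2\leq rp$. Only $O(N^4/r^2)$ pairs of points share a cell. Now apply \eqref{pairs}, which remains valid with $3\gamma$ in place of $\gamma$.
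\end{proof}

\begin{lemma}\label{moment}
Let $\vp=\vp_{\cD,\gamma}$, and let $c\geq0$ be supported on the positive integers up to $N^{1+\delta}$. Then, with $*$ denoting Dirichlet convolution,
\[
\Big\|\sum_ac(a)T_a\vp\Big\|_2^2\ll(\log N)^4\bigg(\Big(\sum_n\frac{(c*c)(n)^2}n\Big)^{1/2}+N^{-\delta}\|c\|_\infty^2\bigg).
\]
\end{lemma}

\begin{proof}
At the cost of a factor $(\log N)^2$ we may assume that $c$ is supported in $[X,2X)$. Put $m(\lambda)=\sum_{b/a=\lambda}c(a)c(b)$, so that $\|m\|_2=\|c*c\|_2$. Let $I(\lambda)$ count the incidences with slope $\lambda$ and parameter $4\gamma$. By \eqref{inner}, the left side is $\ll(N^4\gamma X)^{-1}\sum m(\lambda)I(\lambda)$.

Let $\Lambda$ be a set of slopes with denominators at most $Y\leq4X$. Lemma \ref{rich} gives
\[
\sum_{\lambda\in\Lambda}I(\lambda)\ll(r-1)N^2|\Lambda|+N^4/r+r\gamma Y^2\Sigma^2
\]
for every integer $r\geq1$. We choose $r=\lceil N^2(N^2|\Lambda|+\gamma Y^2\Sigma^2)^{-1/2}\rceil$. Since $\gamma\geq1/N$, this yields
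\[
\sum_{\lambda\in\Lambda}I(\lambda)\ll N^3|\Lambda|^{1/2}+N^2\gamma^{1/2}Y\Sigma+\gamma Y^2\Sigma^2\ll N^4\gamma\big(|\Lambda|^{1/2}+YN^{-\delta}\big).
\]
On slopes with denominator in $(Y/2,Y]$ we have $m\ll\|c\|_\infty^2X/Y$. Apply the last bound to the level sets $\{m>t\}$ among these slopes, and integrate over $t$. If $m_1\geq m_2\geq\dots$ are the values of $m$, then $\int|\{m>t\}|^{1/2}dt\leq\sum m_ii^{-1/2}\ll\|m\|_2\sqrt{\log N}$. Summing over the powers of two $Y$ completes the proof.
\end{proof}

Standard bounds for divisor functions now give, for fixed $j$,
\begin{align}
\|S_{\leq H}\vp\|_2&\ll(\log N)^3&&(H\leq N^{1+\delta}),\label{one}\\
\|S_{H_1}\cdots S_{H_j}\vp\|_2&\ll(\log N)^{O_j(1)}&&(2^jH_1\cdots H_j\leq N^{1+\delta}).\label{many}
\end{align}

\section{Proof of Lemma \ref{main}: An inverse theorem}\label{sec_inv}

\begin{lemma}\label{inverse}
Let $B,B'\subset A$, $H\leq MN$ and $1/N\leq\gamma\leq\gamma_1$. If $\|S_H\vp_{\cD(B,B'),\gamma}\|_2\geq(\log N)^{-10}$, then $E(B)$ and $E(B')$ are at least $N^3\exp(-\ell^7)$.
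\end{lemma}

For $H\ll N^{1/2}$ this follows at once from \eqref{L2}, \eqref{holder} and \eqref{many}. That is the squaring argument of \cite{hb,kw}. The difficulty lies in the larger values of $H$.

\subsection{A first reduction}
Write $(a,b)\wedge(z,z')=az'-bz$. Let $\cF(H)$ be the set of primitive vectors $u=(a,b)$ with $H\leq a<2H$ and slope $b/a\in(1/2,2)$. These slopes are $1/(4H^2)$-separated. We say that $\mathcal R(H,K)$ holds if there are at least $HN^3/K$ triples $(v,w,u)\in B^2\times B'^2\times\cF(H)$ such that $v-w$ has positive coordinates and
\[
|u\wedge(v-w)|\leq KH/N.
\]
Each such triple gives an incidence with parameters $\gamma=K/N$ and $Y=2H$. Throughout this section $\log N\leq K\leq\exp(\ell^4)$.

We have $\langle T_{ga}\vp,T_{gb}\vp\rangle=g^{-1}\langle T_a\vp,T_b\vp\rangle$, and $\sum_{H\leq ga<2H}1/g\leq2$ for each $a$. So \eqref{inner} and the pigeonhole principle show that
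\begin{equation}\label{toR}
\|S_H\vp_{\cD(B,B'),\gamma}\|_2\geq1/K,\quad\gamma\leq K/N\quad\Longrightarrow\quad\mathcal R(H',K^4)\ \text{ for some }H'\leq2H.
\end{equation}
A line with a relevant slope contains about $N/H$ points of $A^2$. We argue differently according to whether this number is large or small.

\begin{lemma}[Rich lines]\label{richcase}
If $\mathcal R(H,K)$ holds with $H\leq N\exp(-\log^3K)$, then $E(B)$ and $E(B')$ are at least $N^3\exp(-O(\log^2K))$.
\end{lemma}

\begin{lemma}[Poor lines]\label{poorcase}
If $\mathcal R(H,K)$ holds with $N/K\leq H\leq KN$, then $\mathcal R(H',K^{O(1)})$ holds for some $H'\leq N\exp(-\frac12\sqrt{\log N})$.
\end{lemma}

These imply Lemma \ref{inverse}. Indeed, by \eqref{toR} we have $\mathcal R(H,K)$ with $K=(\log N)^{40}$ and some $H\leq2MN$. Either Lemma \ref{richcase} applies, or Lemma \ref{poorcase} applies with $\exp(\log^3K)$ in place of $K$. In the second case we then apply Lemma \ref{richcase} with a parameter $\exp(O(\ell^3))$, and obtain energies at least $N^3\exp(-O(\ell^6))$.

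\subsection{Proof of Lemma \ref{richcase}}
Put $\gamma=K/N$. If $H\leq N^{1/2}$, then \eqref{inner} gives $\|S_y\vp_{\cD(B,B'),\gamma}\|_2\geq K^{-O(1)}$ for some $y\leq4H$, and the squaring argument applies. So let $H>N^{1/2}$. We treat $B$; the proof for $B'$ is the same. Put
\[
U=N/H,\qquad\pi_u(v)=\Big\lfloor\frac{u\wedge v}{\gamma H}\Big\rfloor.
\]
A \emph{$u$-line} is a fibre of $\pi_u$ in $B^2$, and a \emph{flag} is a pair $(v,u)\in B^2\times\cF(H)$. In what follows, the use of neighbouring slopes is in the spirit of Solymosi \cite{soly}, and the use of three small projections is in the spirit of Bourgain \cite{bourgain}.

\medskip
\emph{Step 1: Three neighbouring slopes.}
By Lemma \ref{rich}, $O(HN^3/K^2)$ of our triples are $K^2U$-rich incidences. Also, in only $O(HN^3/K^2)$ triples does the $u$-line of $v$ have fewer than $U/K^2$ points, because $(w,u)$ leaves three choices for that line. Hence $\gg N^2H^2/K^3$ flags have a line with at least $U/K^2$ points. We keep only these flags.

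Delete those whose line contains another point at horizontal distance at most $100\gamma H^2$ from $v$. By Lemma \ref{rich} there are $O(H^2N^{2-\delta})$ of them. For a remaining flag, the segment from $v$ to any other point of its line has slope within $1/(100H^2)$ of the slope of $u$.

Divide the slopes into \emph{windows}, which are intervals $I$ of length $K^4/H^2$. There are $O(H^2/K^4)$ windows, each containing $O(K^4)$ slopes. Let $\cV_I^+(v)$ be the set of $w\in B^2$ to the right of $v$ for which the slope of $w-v$ is within $H^{-2}$ of $I$. Define $\cV_I^-(v)$ likewise to the left of $v$. Note that $w\in\cV_I^+(v)$ implies $\cV_I^+(w)\subset\cV_I^+(v)$. Delete the flags with slope in $I$ for which one of $\cV_I^\pm(v)$ has more than $K^8U^2$ points. Since $\sum_{I,v}|\cV_I^\pm(v)|\ll N^4$, this removes $O(N^2H^2/K^4)$ flags.

The pairs $(v,I)$ with at most two remaining flags account for $O(N^2H^2/K^4)$ flags. So $\gg N^2H^2/K^7$ pairs have at least three. By the pigeonhole principle, in each of $\gg H^2/K^7$ windows there are three vectors $u_i=(a_i,b_i)$ and a set $\sigma_0\subset B^2$ with $|\sigma_0|\geq N^2/K^{16}$, such that all flags $(v,u_i)$ with $v\in\sigma_0$ remain. The map $(\pi_{u_1},\pi_{u_2})$ is injective on $\sigma_0$. Let $u_3$ have the middle slope. Then
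\[
n_3u_3=n_1u_1+n_2u_2,
\]
where the integers $1\leq n_i\leq4K^4$ are the absolute values of the three wedge products.

\medskip
\emph{Step 2: New slopes.}
Let $r=\lceil U/K^{19}\rceil$. Let $\sigma_{j+1}$ consist of those $v\in\sigma_j$ which have, on each of their three lines, at least $r$ points of $\sigma_j$ to their right. At most $K^2N^2/U$ lines of each slope meet $\sigma_0$. So $|\sigma_j\setminus\sigma_{j+1}|\ll N^2/K^{17}$, and $|\sigma_3|\geq|\sigma_0|/2$.

For $v\in\sigma_3$ put $G_v=\sigma_1\cap\cV_I^+(v)$. Walking from $v$ to the right along a $u_1$-line and then along a $u_2$-line, we find $r^2$ distinct points of $G_v$. Each $u_i$-line meeting $G_v$ contains at least $r$ points of $\cV_I^+(v)$. Thus
\[
r^2\leq|G_v|\leq K^8U^2,\qquad|\pi_{u_i}(G_v)|\leq K^8U^2/r\quad(i=1,2,3).
\]
Since $n_1\pi_{u_1}+n_2\pi_{u_2}=n_3\pi_{u_3}+O(K^4)$, Lemma \ref{bsg} applies to the image of $G_v$ under $(n_1\pi_{u_1},n_2\pi_{u_2})$.

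Let $1\leq m\leq K^{O(1)}$ and $u'=mn_1u_1+n_2u_2$. By Lemma \ref{bsg} and Cauchy--Schwarz, the function $mn_1\pi_{u_1}+n_2\pi_{u_2}$ takes equal values at $w$ and $w'$ for at least $U^3\exp(-O(\log^2K))$ pairs $w,w'\in G_v$. The pairs with $w=w'$ are negligible, as $U\geq\exp(\log^3K)$. Each $w$ belongs to $G_v$ for at most $K^8U^2$ points $v$. Summing over $v\in\sigma_3$, we get
\begin{equation}\label{newslope}
\#\{w\neq w'\in B^2:\ |u'\wedge(w-w')|\leq K^{O(1)}H/N\}\geq N^2U\exp(-O(\log^2K)).
\end{equation}

\medskip
\emph{Step 3: The choice of $m$.}
Let $j=\lceil4/\delta\rceil$ and $y^j=H^{1-\delta/4}$. Let $\mathcal Q$ be the set of products of $j$ primes from $[y,2y)$, so that $\vartheta=\sum_{q\in\mathcal Q}1/q\gg(\log N)^{-j}$. Put $m_0=\lceil K^{25+j}\rceil$. We want some $m\leq m_0$ for which the first coordinate $f_m=mn_1a_1+n_2a_2$ of $u'$ has a divisor in $\mathcal Q$.

Fix $n_1,n_2$, and let $(a_1,a_2)$ be uniformly distributed on the integer points of $[H,2H)^2$. For $m\neq m'$, the determinant $(m-m')n_1n_2$ of $(f_m,f_{m'})$ is coprime to all elements of $\mathcal Q$. So for $q,q'\in\mathcal Q$ the conditions $q\mid f_m$, $q'\mid f_{m'}$ define a lattice of index $qq'$. It contains the independent vectors $q'(n_2,-mn_1)$ and $q(n_2,-m'n_1)$, of length at most $H^{1-\delta/5}$. The conditions therefore hold with probability $(1+O(H^{-\delta/5}))/(qq')$. The same is true with $q'=1$. Each $f_m$ has $O(1)$ divisors in $\mathcal Q$. Chebyshev's inequality, applied to $\#\{(m,q):q\mid f_m\}$, shows that no suitable $m$ exists with probability
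\[
\ll(m_0\vartheta)^{-1}+H^{-\delta/5}\ll K^{-25}.
\]
There are $O(K^8)$ pairs $(n_1,n_2)$. A given $(a_1,a_2)$ arises from $O(K^8)$ windows, since $0<|a_1b_2-a_2b_1|\leq4K^4$. So only $O(H^2/K^9)$ of our windows have no suitable $m$.

The other windows give distinct vectors $u'$, with coordinates between $H/2$ and $K^{O(1)}H$. Let $\vp=\vp_{\cD(B,B),\gamma'}$ with a suitable $\gamma'=K^{O(1)}/N$. We sum \eqref{newslope} over these vectors and use \eqref{inner}, Cauchy--Schwarz and \eqref{one}. This shows that
\[
\|S_y^jS_{y'}\vp\|_2\geq\exp(-O(\log^2K))
\]
for some $y'\leq K^{O(1)}H^{\delta/4}$. By \eqref{many}, both $\|S_y^{j+1}S_{y'}\vp\|_2$ and $\|S_{y'}^2\vp\|_2$ are at most $(\log N)^{O(1)}$. Two applications of \eqref{holder} give $\|\vp\|_2\geq\exp(-O(\log^2K))$, and \eqref{L2} completes the proof. \qed

\subsection{Proof of Lemma \ref{poorcase}}
Put
\[
r=K^{140},\qquad D=K^{300},\qquad k=\lceil\log^2K\rceil,\qquad P=\exp(\sqrt{\log N}).
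\]
We call a rational matrix \emph{simple} if its entries have numerators and denominators of size $D^{O(1)}$, with a sufficiently large absolute exponent. We shall find many pairs $(v,w)$ whose slope is close to a fraction with a prime factor from $(P,P^2]$ in its denominator.

\medskip
\emph{Step 1: Blocks.}
We have at least $N^4/K^2$ triples, all with $|u\wedge(v-w)|\leq K^2$. Write $v-w=(z,z')$. By \eqref{pairs}, $z$ is long in all but $O(N^{4-\delta/2})$ of them, and then $(v,w)$ determines $u$. We call such a pair an \emph{edge} with \emph{label} $u$.

Let $\nu_iN^2$ be the number of elements of $\cD(A,A)$ in $[2^i,2^{i+1})$. At most $N^4\nu_i(\nu_{i-2}+\dots+\nu_{i+2})$ edges have $z$ in this range. The $i$ with $\nu_i\leq1/(20K^2)$ thus account for at most $N^4/(4K^2)$ edges, and there are at most $20K^2$ other $i$. So we may restrict to $\gg N^4/K^4$ edges with $z\in[Z,2Z)$, where $Z\gg N^{1+\delta}$.

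Call a pair $(v,w)$ \emph{bad} if $(v,w,\lambda)$ or $(w,v,\lambda)$ is an $r$-rich incidence for some $\lambda$, with parameters $\gamma=N^{-1+\delta/4}$ and $Y=N^{1+\delta/4}$. By Lemma \ref{rich} there are $O(N^4/r)$ bad pairs. Delete the bad edges. Then each vertex lies in fewer than $r$ edges with a given label.

This time the windows $I$ have length $D/H^2$. For each of them choose $\lambda_I\in I$, and tile the plane according to the integer parts of $10x/Z$ and $(x'-\lambda_Ix)H^2/(ZD)$. A \emph{block} consists of a window and two of its tiles which are joined by an edge whose label has slope in $I$. Only edges with such labels count as edges of the block. Write $V\subset B^2$ and $W\subset B'^2$ for the points in the two tiles. Every pair in $V\times W$ has $z\asymp Z$ and slope $\lambda_I+O(D/H^2)$. Hence a pair lies in $O(1)$ blocks, and $\sum|V||W|\ll N^4$. A point lies in $O(H^2/D)$ blocks. Consequently we lose only $O(N^4/K^5)$ edges by keeping the blocks which satisfy the following conditions:
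\begin{enumerate}
\item[(i)] the block has at least $K^{-5}|V||W|$ edges;
\item[(ii)] at most $K^{5}r^{-1}|V||W|$ pairs in $V\times W$ are bad;
\item[(iii)] $|V|,|W|\geq D/K^7$.
\end{enumerate}
A vertex has degree $O(Dr)$ in a block, so (i) also implies $|V|,|W|\leq D^2$.

In each window that occurs, fix a label $u_0=(a_0,b_0)$ and an integer vector $u_0'=(a_0',b_0')$ with $u_0\wedge u_0'=1$ and $0\leq a_0'<a_0$. A pair $(a_0,a_0')$ arises from at most two windows. Coordinates in the basis $u_0,u_0'$ are called \emph{local}; they preserve the wedge product. In local coordinates the labels of the window have size $O(D)$. In contrast, $v-w$ has local size $\gg Z/H\geq N^{\delta/2}$ for all $(v,w)\in V\times W$.

\medskip
\emph{Step 2: A rational model for a block.}
We work in local coordinates. By (i) and convexity, there are at least $K^{-15}|V|^3|W|$ quadruples $(v_1,v_2,v,w)$ in which $w$ is adjacent to the other three. In at most $r|V|^2|W|$ of them the edges $v_1w$ and $v_2w$ have the same label. So we can fix $v_1,v_2$ such that the set $W_1$ of their common neighbours with two different labels meets at least $\frac12K^{-15}|V||W|$ edges. Let $V_1$ consist of the $v$ with more than $r$ neighbours in $W_1$. Then there are at least $\eta|V||W|$ edges between $V_1$ and $W_1$, where $\eta=K^{-16}$. Each $v\in V_1$ is joined to $W_1$ by two edges with different labels.

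Put $\Delta=v_2-v_1$. Each edge gives a linear equation $u\wedge v=u\wedge w+O(K^2)$. We solve these by Cramer's rule, first for the points of $W_1$ and then for those of $V_1$. This gives simple $2\times2$ matrices with
\begin{equation}\label{model}
v=v_1+\Theta_v\Delta+O(D^{O(1)}),\qquad w=v_1+\Theta_w\Delta+O(D^{O(1)})\qquad(v\in V_1,\ w\in W_1).
\end{equation}
We may assume that $\det(\Theta_v-\Theta_w)=0$ on every edge between $V_1$ and $W_1$. This is clear if for every such edge the linear form $\xi\mapsto u\wedge(\Theta_v-\Theta_w)\xi$ is zero. If one of these forms is not zero, then $\Delta$ is within $D^{O(1)}$ of its kernel. We then multiply all the matrices on the right by the orthogonal projection onto this kernel. They remain simple, \eqref{model} still holds, and all the determinants vanish.

Write $\det(\Theta_v-\Theta_w)=p_v\cdot q_w$ with $p_v,q_w\in\R^6$. Call a subspace \emph{heavy} if it contains $p_v$ for at least $\eta|V|/4$ points $v\in V_1$. Draw points of $V_1$ at random until the span of their vectors $p_v$ is heavy. At least $\eta|W|/2$ points $w\in W_1$ have $\eta|V|/2$ or more neighbours in $V_1$. Fix such a $w$. While the span is not heavy, the next point is a neighbour of $w$ which enlarges the span with probability at least $\eta/4$. So the final span is orthogonal to $q_w$ with probability at least $(\eta/4)^6$. It follows that there are $V'\subset V_1$ and $W'\subset W_1$ with
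\[
|V'|\geq(\eta/4)|V|,\qquad|W'|\geq(\eta/4)^7|W|,
\]
such that the determinant vanishes on all of $V'\times W'$.

Let $(v,w)\in V'\times W'$. Since $v-w$ is large, \eqref{model} shows that $\Theta_v-\Theta_w$ has rank exactly one. Let $u(v,w)$ be a primitive vector spanning its image. It has local size $D^{O(1)}$, and
\begin{equation}\label{newedge}
|u(v,w)\wedge(v-w)|\leq D^{O(1)}.
\end{equation}
Let $(a,b)$ be its original coordinates. By \eqref{newedge} we have $a\neq0$, and we choose the sign so that $a>0$. Then $b/a=b_0/a_0+O(D/H^2+D^{O(1)}/(aZ))$. Either $(a,b)=u_0$ or $|b/a-b_0/a_0|\geq1/(aa_0)$, and in both cases
\begin{equation}\label{size}
H/D\ll a\leq D^{O(1)}H.
\end{equation}
In particular $(v,w,b/a)$ is an incidence for the parameters which define bad pairs.

Now choose $k$ points from each of $V'$ and $W'$, independently at random. By (ii), each of the $k^2$ pairs is bad with probability at most $K^{-1}$. Two given pairs are both not bad and have the same $u(v,w)$ with probability at most $r/\min(|V'|,|W'|)$, which is at most $K^{-1}$ by (iii). So for some choice the vectors $u(v,w)$ take at least $m=\lceil k^2/2\rceil$ distinct values. Up to sign, their local coordinates are determined by $2k$ simple matrices.

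We conclude that there is a list of $D^{O(k)}$ sets, independent of the block, with the following properties. Each set consists of $m$ pairwise non-proportional primitive vectors of size $D^{O(1)}$. In each block, all members of one of these sets occur as local coordinates of vectors $\pm u(v,w)$.

\medskip
\emph{Step 3: Sieving.}
Fix a set from the list. A member $(n,n')$ has first original coordinate $na_0+n'a_0'$. Modulo a prime $p\in(P,P^2]$ these $m$ forms in $(a_0,a_0')$ are pairwise independent. So their product vanishes with density $\rho(p)=(m(p-1)+1)/p^2$, and $m/2\leq\sum_p\rho(p)\leq m$. We truncate inclusion--exclusion after $10m$ primes, as in Brun's pure sieve. The proportion of $(a_0,a_0')\in[0,2H)^2$ for which no form has a prime factor in $(P,P^2]$ is then at most
\[
\prod_p(1-\rho(p))+\frac{m^{10m+1}}{(10m+1)!}+O\Big(\frac{P^{40m}}H\Big)\ll e^{-m/2}.
\]
Summing over the list, we see that this happens for at most $H^2D^{O(k)}e^{-k^2/4}\leq H^2/D^3$ windows. A window carries $O(DrN^2)$ edges, so we may discard these windows.

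At least $N^4/D^{O(1)}$ blocks remain. Each contains a pair satisfying \eqref{newedge} and \eqref{size} for which $a$ has a prime factor in $(P,P^2]$, and a pair lies in $O(1)$ blocks. Let $\vp=\vp_{\cD(B,B'),\gamma'}$ with a suitable $\gamma'=K^{O(1)}/N$. By \eqref{inner}, Cauchy--Schwarz and \eqref{one}, there are $y\in[P/2,P^2]$ and $y'\leq K^{O(1)}N/y$ with $\|S_yS_{y'}\vp\|_2\geq K^{-O(1)}$. By \eqref{many} we have $\|S_y^2S_{y'}\vp\|_2\leq K^{O(1)}$. Hence $\|S_{y'}\vp\|_2\geq K^{-O(1)}$ by \eqref{holder}, and \eqref{toR} completes the proof. \qed

\section{Proof of Lemma \ref{main}: Differences in progressions}\label{sec_prog}

\subsection{Fractions in a progression}
The next lemma is a form of Gallagher's larger sieve \cite{gallagher}. Its use in Section \ref{sec_exc} is related to the differenced larger sieve of Green and Harper \cite{gh}. Let $\Omega(q)$ be the number of prime factors of $q$, counted with multiplicity. In this section $*$ denotes convolution on $\R$.

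\begin{lemma}\label{sieve}
Let $\phi\geq0$ be continuous and compactly supported, with $0\leq\widehat\phi(\xi)\leq N^{10}/(1+\xi^2)$. For $z\geq1$, $1\leq H\leq N^2$ and integers $k,w\geq1$,
\[
\sum_{\substack{H\leq q<2H\\ \Omega(q)\leq w}}\ \sum_{|m|\leq kq}\phi\Big(\frac{mz}q\Big)\ll kH(\log N)^w\phi(0)+\frac{H^2}z\widehat\phi(0)+\frac1N.
\]
\end{lemma}

\begin{proof}
Let $\chi(t)=\max(1-|t|/(2kz),0)$ and $F=\widehat{\phi\chi}=\widehat\phi*\widehat\chi$. Then $0\leq F(\xi)\ll N^{10}/(1+\xi^2)$ and $F(0)\leq\widehat\phi(0)$. By Poisson summation, the inner sum is at most $\frac{2q}z\sum_{q\mid n}F(n/z)$, and
\[
\frac1z\sum_{n\in\Z}F(n/z)=\sum_{m\in\Z}(\phi\chi)(mz)\leq2k\phi(0).
\]
The term $n=0$ gives the second term of the bound. Let $j=\lfloor\log N\rfloor$. If $n\neq0$ has fewer than $j$ distinct prime factors below $2H$, then at most $j^w$ of our $q$ divide $n$. These $n$ give the first term. The number of other $n$ with $0<|n|\leq T$ is at most $2T(2\ell)^j/j!\leq TN^{-20}$, so they contribute $O(H^2N^{-10})$.
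\end{proof}

For a progression $\cB$ of rank $d$, put $g_\cB=|\cB|^{-1}\mathbf 1_{2\cB}*\mathbf 1_{2\cB}$. Then
\[
\mathbf 1_\cB\leq g_\cB\leq2^d\mathbf 1_{4\cB},\qquad0\leq\widehat{g_\cB}\leq4^d|\cB|.
\]
All progressions below satisfy $4^d|\cB|\leq N^{o(1)}$. Then $2\cB$ has at most $N^{1+o(1)}$ components, so Lemma \ref{sieve} applies to $g_\cB$ and to $g_\cB*g_{\cB'}$.

\subsection{Discarding the unstructured differences}
Repeated use of Lemma \ref{freiman} gives a partition $A=A_0\cup A_1\cup\dots\cup A_J$, with $J\leq L$ and $E(A_0)<N^3\exp(-\ell^7)$. For $i\geq1$ we have $A_i+[-\gamma_1,\gamma_1]\subset\cB_i$, with $\cB_i$ as in that lemma. Call a pair $(i,j)$ with $i,j\geq1$ \emph{close} if $|\cB_i+\cB_j|\leq L^{20}$. Let $\cD_1$ consist of the long differences coming from close pairs, and let $\cD_0$ consist of all other long differences. We claim that
\begin{equation}\label{D0}
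\|S_H\vp_{\cD_0,\gamma}\|_2\ll(\log N)^{-10}\qquad(H\leq MN,\ 1/N\leq\gamma\leq\gamma_1).
\end{equation}

For the differences involving $A_0$ this follows from Lemma \ref{inverse}. Let $\vp$ be the part of $\vp_{\cD_0,\gamma}$ coming from pairs $(i,j)$ which are not close. For such a pair,
\[
\vp_{\cD(A_i,A_j),\gamma}\leq\mathbf 1_{\cB_i}*\mathbf 1_{\cB_j}\leq\phi_{ij}:=g_{\cB_i}*g_{\cB_j}.
\]
On $\cB_i+\cB_j$ we have $\mathbf 1_{5\cB_i}*\mathbf 1_{5\cB_j}\geq|4\cB_i\cap4\cB_j|$. Hence
\[
\phi_{ij}(0)\leq L^2|4\cB_i\cap4\cB_j|\leq L^2\,\frac{|5\cB_i||5\cB_j|}{|\cB_i+\cB_j|}\leq L^{-11}.
\]
Let $w=\lfloor\ell^2\rfloor$, and split $S_H=S'+S''$ according to whether $\Omega(a)\leq w$ or not. We have
\[
\sum_{n\leq4H^2,\ \Omega(n)>w}\frac{d(n)^2}n\leq(2/3)^w\sum_{n\leq4H^2}\frac{(3/2)^{\Omega(n)}d(n)^2}n\ll(2/3)^w(\log N)^6,
\]
so Lemma \ref{moment} shows that $\|S''\vp\|_2\ll(\log N)^{-10}$. The function $\vp$ is supported on $z\gg N^{1+\delta}$, so Lemma \ref{sieve} gives
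\[
\|S'\vp\|_2^2\leq\frac1H\int\vp(z)\sum_{\substack{H\leq q<2H\\ \Omega(q)\leq w}}\ \sum_{1\leq m\leq2q}\vp\Big(\frac{mz}q\Big)dz\ll J^2\big((\log N)^wL^{-11}+N^{-\delta/2}\big)\ll L^{-1}.
\]
This proves \eqref{D0}.

\subsection{The exceptional set}\label{sec_exc}
Now take $w=\lceil100\log L\rceil$, $k=\lceil(\log N)^wL^{40}\rceil$ and $H_0=3k$. Thus $\log H_0\ll\ell^{51}$. The numbers $z_0=\lfloor Nz\rfloor/N$ with $z\in\cD_1$ take at most $NL^{22}$ values, because $[z_0,z_0+1/N]\subset\cB_i+\cB_j$ for some close pair. Call $a\in[H_0,MN]$ a \emph{denominator for $z_0$} if $bz_0/a\in\cB_i+\cB_j$ for some close pair $(i,j)$ and some $1\leq b\leq a$ coprime to $a$.

Fix $z_0$ and $(i,j)$, and put $\cB=k(\cB_i+\cB_j+\{0,\pm z_0\})$. For $a,b$ as above, this progression contains the $k^2$ distinct points $(mb+m'a)z_0/a$ with $1\leq m,m'\leq k$. Apply Lemma \ref{sieve} to $g_\cB$, with $2k$ in place of $k$. It shows that the number of such $a\in[H,2H)$ with $\Omega(a)\leq w$ is
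\[
\ll k^{-2}\big(kH(\log N)^wL^2+H\big)\ll HL^{-38}.
\]
The number of $a\in[H,2H)$ with $\Omega(a)>w$ is $\ll H(2/3)^w(\log N)^2\ll HL^{-38}$. So each $z_0$ has $O(HL^{-36})$ denominators in $[H,2H)$.

Let $\cX_1$ be the set of $\alpha\in[-1,1]$ such that $\|\alpha z_0/a\|\leq(s+1)/(Na)$ for some $z_0$ and some denominator $a$ for $z_0$. Each pair $(z_0,a)$ contributes measure $O(1/(Na))$, and therefore $\mu(\cX_1)\ll L^{-13}$. If $z,z'\in\cD_1$ are resonant of height $a>H_0$, then $|bz_0/a-z'|\leq2\gamma_1$ by \eqref{resonant}. Thus $a$ is a denominator for $z_0$, and $\cC_{z,z'}\subset\cX_1$. We put $\cX=\cX_1\cup[-1/M,1/M]$.

\subsection{Small heights, and the end of the proof}
For small heights we combine the incidence bound with a high moment, as Bloom and Walker \cite{bw} did for integers, following \cite{lr}. Let $\vp=\vp_{\cD(A,A),\gamma}$, $\epsilon=E(A)/N^3+1/M$ and $j=\lceil\sqrt{\ell/\log\ell}\rceil$. The coefficients of $S_{\leq H_0}^j$ are bounded by the divisor function $d_j$ and by $H_0^j=N^{o(1)}$. Since $d_{2j}^2\leq d_{4j^2}$, Lemma \ref{moment} gives
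\[
\|S_{\leq H_0}^j\vp\|_2^2\ll(\log N)^4\prod_{p\leq H_0}(1-1/p)^{-2j^2}\leq(\log N)^4\ell^{104j^2}.
\]
By \eqref{L2} and \eqref{holder},
\begin{equation}\label{small}
\|S_{\leq H_0}\vp\|_2^2\ll\epsilon\,(\log N)^{6/j}\ell^{104j}\ll\epsilon\exp\big(111\sqrt{\ell\log\ell}\big).
\end{equation}

We now estimate the last term of \eqref{second}, using \eqref{contribution}. The pairs of height at most $H_0$ are covered by \eqref{small}. The pairs with a member in $\cD_0$ contribute $O(1/M)$, by \eqref{D0} and \eqref{one}. All other pairs contribute nothing, by the choice of $\cX_1$. Hence
\[
\int_{[-1,1]\setminus\cX}R^2\,d\mu\leq4s^2+O\Big(\epsilon\exp\big(112\sqrt{\ell\log\ell}\big)\Big).
\]
Also, \eqref{second}, \eqref{contribution} and \eqref{one} give $\int_{|\alpha|>1/M}R^2\,d\mu\ll(\log N)^7$. By Cauchy--Schwarz and \eqref{expect} we get $\int_\cX R\,d\mu\ll1/M$, and so $\int_{[-1,1]\setminus\cX}R\,d\mu=2s+O(1/M)$. Expanding $(R-2s)^2$ proves Lemma \ref{main}. \qed

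\section{Proof of Theorem \ref{th1}: conclusion of the proof}\label{sec_end}

Take $C=C_0+1$ and fix $\eta>0$. By \eqref{expect}, Lemma \ref{main} and the inequalities of Markov and Chebyshev,
\[
\mu\big\{\alpha:|R_N(s,\alpha)-2s|>\eta\big\}\ll_\eta(\log N)^{-1}\exp\big(-\sqrt{\log_2N\log_3N}\big).
\]
This is summable along $N_j=\lceil(1+\eta)^j\rceil$. By the Borel--Cantelli lemma, almost every $\alpha$ has the property that for all rational $s,\eta>0$ we have $|R_{N_j}(s,\alpha)-2s|\leq\eta$ for all large $j$. With $\beta=1+2\eta$, for $N_j\leq N\leq N_{j+1}$ and large $j$ we have
\[
\beta^{-1}R_{N_j}(s/\beta,\alpha)\leq R_N(s,\alpha)\leq\beta R_{N_{j+1}}(\beta s,\alpha).
\]
Letting $\eta\to0$ gives $R_N(s,\alpha)\to2s$ for rational $s$, and then for all $s$ by monotonicity. \qed

\section{Proof of Theorem \ref{th2}}

Let $b_k$ be the number of positive differences in $[k,k+1)$, so that $\sum b_k^2\leq E_N^*$. Differences exceeding $N^2$ contribute at most $N$ to $\Sigma_N$. Since the gaps are bounded below,
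\[
\Sigma_N\ll N+\sum_{0\leq k\leq N^2}\frac{b_k}{\sqrt{k+1}}\ll\sqrt{E_N^*\log N}.
\]
This gives \eqref{growth}. Condition \eqref{energy} holds because $E^*_{N,1/N}\leq E_N^*$. \qed

\section{Proof of Theorem \ref{th3}}\label{sec_ex}

For each large $i$ we construct a block $B_i$ of $N=2^i$ positive integers. It contains arithmetic progressions whose common differences have a large GCD sum, in the manner of G\'al \cite{gal}.

Let $k=\lfloor(\log i)/10\rfloor$, and let $y\ll k\log k$ be the $2k$-th prime. Let $\mathcal G$ be the set of products of $k$ distinct primes up to $y$, so that $G=|\mathcal G|\leq i^{1/7}$. For $g,g'\in\mathcal G$ put $h(g,g')=\max(g,g')/\gcd(g,g')$. Exchanging $j=\lfloor k/(2\sqrt y)\rfloor$ prime factors of $g$ shows that, for an absolute $c>0$,
\[
\Gamma_g:=\sum_{g'\in\mathcal G}\frac1{h(g,g')}\geq\binom kj^2y^{-j}\geq4^j\geq\Gamma:=\exp\big(2c\sqrt{\log i/\log_2i}\big).
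\]
Put $\epsilon=1/(i\sqrt\Gamma)$ and $n=\lfloor N(\epsilon/\sum_g\Gamma_g)^{1/3}\rfloor$. Then $nG\leq N$. Let $B_i$ consist of one translate of each progression $\{g,2g,\dots,ng\}$, together with $N-nG$ single points. We place these pieces so far apart that $x_1+x_3=x_2+x_4$ forces both sides to use the same two pieces. The additive energy of $B_i$ is then
\[
\ll N^2+\sum_{g,g'}n^2\Big(1+\frac n{h(g,g')}\Big)\ll\epsilon N^3.
\]

Let $q_g=n^2\Gamma_g/(100N)$. Consider the distinct integers $Q=gq$, where $g\in\mathcal G$, $q\leq q_g$, and $q$ has no prime factor up to $y$. Put $\psi_Q=q/(nN)$, and let $\mathcal E_Q\subset\R/\Z$ be the set of $\alpha$ with $|Q\alpha-a|\leq\psi_Q$ for some $a$ coprime to $Q$.

Let $\alpha\in\mathcal E_Q$ and $g'\in\mathcal G$. For $1\leq m\leq n/(2qh(g,g'))$, the number $z=mq\operatorname{lcm}(g,g')$ occurs at least $n/2$ times as a difference in the progression belonging to $g'$. It satisfies $\|z\alpha\|\leq mh(g,g')\psi_Q\leq1/(2N)$. So the number of unordered pairs in $B_i$ whose difference $z$ has $\|z\alpha\|\leq1/(2N)$ is at least
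\begin{equation}\label{manypairs}
\frac n2\Big(\frac{n\Gamma_g}{2q}-G\Big)\geq24N.
\end{equation}

Put $\Psi=\sum_gq_g^2/(nN)$, so that $\epsilon\Gamma\ll\Psi\ll\epsilon G\leq i^{-6/7}$. The admissible $q$ have density $\gg1/\log y$, and the reduced residues modulo $Q$ have density $\gg1/\log i$. Hence $\sum|\mathcal E_Q|\gg\Psi/(\log i)^2$. For $Q\neq Q'$ we have the classical bound $|\mathcal E_Q\cap\mathcal E_{Q'}|\ll\psi_Q\psi_{Q'}$ of Duffin and Schaeffer \cite{ds}. The intersections therefore have total measure $O(\Psi^2)$. So the union $\mathcal U_i$ of the $\mathcal E_Q$ satisfies
\[
|\mathcal U_i|\gg\Psi/(\log i)^2\gg1/i.
\]

Let $(x_n)_n$ enumerate the union of the dilates $M_iB_i$. We let the integers $M_i$ grow so quickly that the blocks appear in order and $x_{n+1}-x_n\geq n$. We also make $M_{i+1}/M_i$ a multiple of the denominators of all endpoints of $\mathcal U_i$. Then the events $M_i\alpha\in\mathcal U_i$ are independent on $\R/\Z$, so almost surely infinitely many of them occur. If $N'<2^{i+1}$ is the index at which the $i$-th block ends, then $M_i\alpha\in\mathcal U_i$ implies $R_{N'}(1,\alpha)\geq24$ by \eqref{manypairs}. So the pair correlation is not Poissonian. Finally, the fourth root of the additive energy is an $L^4$ norm, and is therefore subadditive over the blocks. This gives the stated energy bound for all $N$. \qed

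\section{Closing remarks}\label{sec_close}

The statement one would most like to have is Theorem \ref{th1} with \eqref{growth} replaced by $x_{n+1}-x_n\gg1$. That condition gives only $\Sigma_N\ll N^{3/2}$, so we fall short of it by an arbitrarily small power of $N$. The power is needed above all in \eqref{many}, which allows us to append one more factor to a product of length about $N$. Sequences such as $n+\log n$ and $n\log n$, treated by Tan, Zhang and Zhou \cite{tzz}, are not covered. For integer sequences \eqref{growth} can be dropped, since replacing $A$ by $N^2\cdot A$ does not change the distribution of $R_N$.

\medskip
\noindent{\bf Open Problem 1:} Does \eqref{energy} imply Poissonian pair correlation for almost all $\alpha$, for every real sequence with $x_{n+1}-x_n\gg1$?

\medskip
\noindent{\bf Open Problem 2:} For real sequences satisfying \eqref{growth}, determine the exact order of the exponent in \eqref{energy}. By Theorems \ref{th1} and \ref{th3} it lies between $\sqrt{\log_2N/\log_3N}$ and $\sqrt{\log_2N\log_3N}$.

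\end{document}
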